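\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[square,authoryear]{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\bfi}{\bfseries\itshape}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\pf}{\noindent\textit{Proof} : }
\newcommand{\qed}{$\,\,\blacksquare$\medskip}

\begin{document}

\title{The vanishing viscosity limit of the MHD equations in a no-slip container}
\author{Claude}
\date{Autonomous unpublished manuscript}
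\maketitle

\begin{abstract}
We prove the vanishing viscosity limit for the three dimensional incompressible MHD equations with no-slip condition in a bounded domain, provided that the magnetic field lines tangent to the wall curve out of the fluid. The normal field may change sign, as it must in a ball. For zero resistivity and smooth compatible data of any size there is no boundary layer: the solution is smooth in time, position, and viscosity, up to the wall and up to zero viscosity. We also prove local existence for the ideal limit problem, and convergence of Leray--Hopf solutions when viscosity and resistivity vanish in any ratio.
\end{abstract}

\section{Introduction}

Whether a viscous fluid which sticks to the wall of its container approaches an ideal fluid as the viscosity tends to zero is one of the basic questions of hydrodynamics. The obstacle is the boundary layer. For the Navier--Stokes equations, \cite{Kato1984} gave a necessary and sufficient condition for convergence. It has been verified only in special settings, such as analytic data (\cite{SaCa1998}) or vorticity initially supported away from the wall (\cite{Maekawa2014}). We study the same question for a conducting fluid in a bounded domain $\Omega\subset\mathbb{R}^3$:
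\begin{equation}\label{mhd}
\begin{aligned}
&\partial_tu+u\cdot\nabla u-B\cdot\nabla B+\nabla p=\nu\Delta u+f,\\
&\partial_tB=\curl(u\times B),\qquad \dv u=\dv B=0,\\
&u|_{\partial\Omega}=0,\qquad (u,B)|_{t=0}=(u_0,b).
\end{aligned}
\end{equation}

It is known that the magnetic field can help. \cite{LiXiYa2019} justified the Prandtl expansion for a two dimensional resistive fluid with a nondegenerate tangential field. If the field is everywhere transverse to the wall, no strong layer forms. This was proved for \eqref{mhd} in a half space by \cite{LiXiYa2021}, and for compressible fluids in a half plane by \cite{CuLiXi2021,CuLiXi2022}. These papers obtain conormal bounds uniform in $\nu$. In general bounded domains there are uniform estimates for Navier slip conditions (\cite{DuLu2024}) and convergence criteria that assume bounds on the viscous solutions (\cite{NeTaTaZh2026}).

Transversality excludes every container with connected boundary, since the total flux of $B$ through the wall is zero. The field must be tangent somewhere, and at such points the boundary matrix of the ideal system changes rank. \cite{YaMa1991} solved the compressible ideal problem when $B\cdot n$ vanishes either everywhere or nowhere. As explained in \cite{Secchi2024}, where a quarter space is treated by reflection, there is no general regularity theory for the remaining case. To our knowledge, both the existence of the incompressible ideal flow and the vanishing viscosity limit were open when $B\cdot n$ changes sign.

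Our main purpose is to settle these two questions under one geometric hypothesis, stated in \eqref{convex} below. We show that smooth compatible data generate a unique smooth ideal flow $(u,B)$ (Theorem \ref{ideal}). For a smooth family of compatible data, the viscous solutions then exist, for small $\nu$, on every compact interval $[0,T]$ of its lifespan, and
\begin{equation}\label{expansion}
(u^\nu,B^\nu)=(u,B)+\sum_{i=1}^k\nu^i(u^{(i)},B^{(i)})+O(\nu^{k+1})
\quad\text{in }C^r([0,T]\times\Ob)
\end{equation}
for all $k$ and $r$ (Theorem \ref{limit}). Thus all derivatives, and not only the conormal ones, stay bounded. Every such ideal flow is obtained in this way, with the force unchanged (Theorem \ref{every}). No smallness, symmetry, or analyticity is assumed.

Our second purpose is to allow a resistivity $\kappa>0$ and a perfectly conducting wall. All Leray--Hopf solutions with the data of the ideal flow converge to it in energy norm, at the rate $\nu+\kappa^{3/4}$ (Theorem \ref{resistive}).

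As in \cite{EbMa1970}, who proved the inviscid limit on closed manifolds, we work in material representation. There MHD is a wave equation along the field lines (\cite{Newcomb1962}). From \cite{Lindblad2005} we take the use of the Nash--Moser theorem in these variables and of Lie derivatives that respect the divergence constraint. Commuting with tangential vector fields does not close the estimates at a tangency, since their brackets with $b$ are transverse there. The main new ingredient is a second order operator which preserves both constraints on the velocity and almost commutes with $b\cdot\nabla$. It degenerates at the wall like the Zernike and Legendre operators used for the X-ray transform by \cite{Monard2019} and \cite{MiMoZo2022}, and for rotating ellipsoids by \cite{CoVi2023}. In the associated norms a normal derivative counts twice, as in \cite{Chen2007}.

Section 2 contains the material representation and the compatibility conditions. Section 3 constructs the operator just described. Section 4 solves the linearized problem with estimates independent of $\nu$. Section 5 proves the nonlinear results, and Section 6 deals with positive resistivity.

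\medskip

It remains to fix the setting. The domain $\Omega$ is bounded, connected, and $C^\infty$, with outward normal $n$. Let $\rho\in C^\infty(\Ob)$ be positive in $\Omega$ and equal to the distance to $\partial\Omega$ near $\partial\Omega$. A vector field $X$ acts componentwise on vector valued functions, $Xh=\partial_Xh=X\cdot\nabla h$. It is {\bfi tangential\/} if $X\rho=0$ on $\partial\Omega$. We write $(\,,)$ for the $L^2(\Omega)$ inner product and set
\[
\cV:=\{\xi\in C^\infty(\Ob,\mathbb{R}^3)\mid \dv\xi=0,\ \xi|_{\partial\Omega}=0\}.
\]
Forces are smooth on $\mathbb{R}\times\Ob$. A smooth divergence free field $b$ is called {\bfi convex at the wall\/} if, with $y:=\partial_b\rho$,
\begin{equation}\label{convex}
\partial_by<0\quad\text{at every point of $\partial\Omega$ where }y=0.
\end{equation}
This condition is unchanged if $\rho$ is multiplied by a positive function, and it is open in the $C^1$ topology. It holds for transverse fields. It also holds for every field close to a nonzero constant one if $\partial\Omega$ has positive principal curvatures. It excludes the tangencies called bald patches, where current sheets are expected (\cite{TiPrDe1993}); we prove nothing about those.

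For an ideal fluid, the conducting wall conditions $u\cdot n=0$ and $n\times(u\times B)=0$ give $(B\cdot n)u=0$. Under \eqref{convex} the zeros of the normal field form curves. Hence $u|_{\partial\Omega}=0$ is the correct boundary condition for $\nu=0$ as well.

\section{The geometry of the MHD equations}

The flow of a time dependent field in $\cV$ is a curve of volume preserving diffeomorphisms of $\Ob$ that fix $\partial\Omega$ pointwise. For any curve $\eta$ of diffeomorphisms of $\Ob$ put $F:=D\eta$, $J:=\det F$, $(\gamma^{ij}):=(F^TF)^{-1}$, and
\[
\cA(\eta):=\eta_{tt}-\partial_b^2\eta-\nu\,\partial_i(\gamma^{ij}\partial_j\eta_t)-f(t,\eta).
\]

\begin{lemma}[Material representation]\label{material}
Let $u\in C^\infty([0,T],\cV)$, let $\eta$ be its flow, and let $\dv b=0$.\\
$(1)$ The divergence free solution of the induction equation with $B(0)=b$ is given by $B\circ\eta=\partial_b\eta$. If $b$ is convex at the wall, so is $B(t)$.\\
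$(2)$ For any smooth $p$, with $q:=p\circ\eta$, we have
\[
F^T\cA(\eta)+\nabla q=F^T\big(\partial_tu+u\cdot\nabla u-B\cdot\nabla B+\nabla p-\nu\Delta u-f\big)\circ\eta.
\]
\end{lemma}
\pf Both $B\circ\eta$ and $\partial_b\eta$ solve $\partial_tv=(Du\circ\eta)v$ with $v(0)=b$. So $B$ is the push forward of $b$, which is divergence free since $J=1$. As $\rho\circ\eta$ is a positive multiple of $\rho$, condition \eqref{convex} is preserved. Part (2) follows from the chain rule, which gives $(B\cdot\nabla B)\circ\eta=\partial_b^2\eta$ and, since $J=1$, $(\Delta u)\circ\eta=\partial_i(\gamma^{ij}\partial_j\eta_t)$.\qed

\begin{lemma}\label{unique}
For each $\nu\geq0$, problem \eqref{mhd} has at most one smooth solution $(u,B)$.
\end{lemma}
\pf Let $(u',B')$ be another one, $w=u'-u$, and $\beta=B'-B$. Then
\[
\frac12\frac{d}{dt}\big(\|w\|_{L^2}^2+\|\beta\|_{L^2}^2\big)+\nu\|\nabla w\|_{L^2}^2=\mathcal{Q}(w,\beta)+\int_\Omega B'\cdot\nabla(w\cdot\beta),
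\]
where
\begin{equation}\label{Q}
\mathcal{Q}(w,\beta):=(\beta\cdot\nabla B-w\cdot\nabla u,w)+(\beta\cdot\nabla u-w\cdot\nabla B,\beta).
\end{equation}
The last integral is zero because $w|_{\partial\Omega}=0$, and Gronwall's inequality applies.\qed

Differentiating \eqref{mhd} formally in time determines, recursively, the values $u_j,B_j,p_j$ of the $j$th time derivatives at $t=0$. Here $p_j$ is the mean zero solution of the Neumann problem which makes $u_{j+1}$ divergence free and tangential.

\begin{definition}
The data $(u_0,b,f)$, with $\dv b=0$, are {\bfi compatible\/} for the viscosity $\nu$ if $u_j\in\cV$ for all $j\geq0$. A {\bfi compatible family\/} is a family $(u_0^\nu,b^\nu,f^\nu)$, $0\leq\nu\leq\nu_1$, jointly smooth in all variables, whose member of index $\nu$ is compatible for the viscosity $\nu$.
\end{definition}

\noindent\textbf{Remark} Compatibility is necessary for the existence of a smooth solution. Here are three sources of examples.

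(1) Any pair $u_0\in\cV$, $b$ is compatible with suitable forces. Take $u\equiv u_0$ and $p=0$, and define $f$ near $t=0$ by the first equation.

(2) If $u_0=0$, $b\cdot\nabla b$ is a gradient, and $f$ vanishes to infinite order at $t=0$, the same data are compatible for every $\nu$.

(3) Let $e$ be a constant vector and let $a^\pm$ be smooth divergence free fields on $\mathbb{R}^3$, of any size, whose supports lie in $\Ob$ and have disjoint interiors. The Alfv\'en waves $u=a^+(x+te)+a^-(x-te)$, $B=e+a^+(x+te)-a^-(x-te)$ satisfy the unforced ideal equations and the boundary condition to infinite order at $t=0$. So their initial values are compatible for $\nu=0$, $f=0$.

\section{An operator adapted to the magnetic field}\label{operator}

We use three classes of matrix differential operators with coefficients in $C^\infty(\Ob)$. The class $\cD^0$ consists of the multiplication operators. The class $\cD^1$ consists of the operators of order at most one involving only tangential fields. The class $\cD^2$ consists of the operators whose entries have the form $c^{ij}\partial_i\partial_j+c^i\partial_i+c^0$, where the symmetric matrix $c=(c^{ij})$ satisfies $c\nabla\rho=0$ on $\partial\Omega$. Thus $\cD^2$ contains $\cD^1\cD^1$ and all first order operators. Let $\cD^k$ be spanned by the products of such operators whose indices add up to at most $k$. In formulas, $\cD^k$ stands for some element of this class.

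The formal adjoint $P\mapsto P^\dagger$ preserves each class, and
\begin{equation}\label{parts}
(v,P\varphi)=(P^\dagger v,\varphi)\quad\text{if }P\in\cD^1,\text{ or if }P\in\cD^2\text{ and }\varphi|_{\partial\Omega}=0.
\end{equation}

Consider the closed four dimensional manifold
\[
M:=\{(x,\zeta)\in\Ob\times\mathbb{R}^2\mid|\zeta|^2=\rho(x)\},
\]
on which the circle acts by rotating $\zeta$. We regard functions on $\Ob$ as invariant functions on $M$. We denote by $\|\cdot\|_k$ and $|\cdot|_k$ the norms of $H^k(M)$ and $C^k(M)$. The symbols $\nabla$ and $\partial_i$ always refer to $x\in\Omega$.

\begin{lemma}\label{spaces}
$(1)$ $C^\infty(\Ob)$ is the space of smooth invariant functions on $M$, and $\|\cdot\|_0$ is equivalent to the norm of $L^2(\Omega)$.\\
$(2)$ If $P\in\cD^l$, then $\|Ph\|_k\lesssim\|h\|_{k+l}$.\\
$(3)$ If $\int_\Omega h=0$, then $\|h\|_{k+1}\lesssim\|\nabla h\|_k$.\\
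$(4)$ There is a linear map $\mathcal{B}$, defined on smooth functions of mean zero, such that $\dv\mathcal{B}h=h$, $\mathcal{B}h|_{\partial\Omega}=0$, and $\|\mathcal{B}h\|_k\lesssim\|h\|_k$ for all $k\geq0$.
\end{lemma}
\pf Take collar coordinates $(\sigma,z)$ with $\sigma\in\partial\Omega$ and $z=\rho$. Then $(\sigma,\zeta)$ are coordinates on $M$, $z=|\zeta|^2$, and $\partial_z(z\partial_z)=\frac14\Delta_\zeta$. Away from the collar $M$ is a product with a circle. The equivalence of the $L^2$ norms follows. The average
\[
Ih:=\frac1z\int_0^zh\,dz'=2\int_0^1h(\sigma,s\zeta)\,s\,ds
\]
is bounded on each $H^k$ in the variables $(\sigma,\zeta)$, because the dilation by $s\leq1$ has norm at most $s^{-1}$. Since $\partial_z=\frac14I\Delta_\zeta$, the operator $\partial_z$ preserves smooth invariant functions and costs two derivatives. This proves (1).

A tangential field $X$ lifts to the smooth field $X+(X\rho/2\rho)\,\zeta\cdot\partial_\zeta$ on $M$. In the collar, $\cD^2$ is spanned over the smooth functions by $\cD^1\cD^1$, $\partial_z(z\partial_z)$, and $\partial_z$. This proves (2).

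A smooth vector field on $M$, applied to $h$, gives a combination of the $\partial_ih$ with coefficients in $C^\infty(M)$. With the Poincar\'e inequality this proves (3).

For (4), write $dx=\omega\,d\sigma\,dz$ and let $\xi_1:=\chi(z)\,\omega^{-1}z\,I(\omega h)\,\partial_z$, where $\chi$ is a cutoff equal to $1$ near $0$. Then $\xi_1$ vanishes on $\partial\Omega$. The function $h-\dv\xi_1$ has mean zero and is supported in a fixed compact subset of $\Omega$. Apply to it the Bogovskii operator of a smooth connected subdomain $\Omega'\Subset\Omega$ containing this set (\cite{Galdi2011}, Section III.3), and add the result to $\xi_1$.\qed

We shall use the standard inequalities
\begin{equation}\label{moser}
\begin{aligned}
\|Gh\|_k&\lesssim|G|_0\|h\|_k+|G|_k\|h\|_0,\\
\|[P,G]h\|_0&\lesssim|G|_1\|h\|_{k-1}+|G|_k\|h\|_0,
\end{aligned}
\end{equation}
where $P$ is a scalar differential operator of order $k$ on $M$. In the rest of this section $b$ is convex at the wall and $y=\partial_b\rho$.

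\begin{lemma}\label{fields}
There are smooth vector fields $N,X_1,\dots,X_r$ on $\Ob$, spanning $\mathbb{R}^3$ at each point, with the following properties. Near $\partial\Omega$ we have $N\rho=1$, $X_k\rho=0$, and
\begin{equation}\label{key}
2\sum_k(X_ky)X_k=yN-b.
\end{equation}
\end{lemma}
\pf In a collar, the fields $Y:=b-y\nabla\rho$ and $Z_i:=e_i-(\partial_i\rho)\nabla\rho$ annihilate $\rho$; here $(e_i)$ is the standard basis. Let $\theta:=-Yy$. By \eqref{convex}, $\theta>0$ at the boundary points where $y=0$. So $\lambda:=\theta+Cy^2$ is positive in a smaller collar if $C$ is large. Take for the $X_k$ the seven fields
\[
(2\lambda)^{-1/2}Y,\qquad yZ_i,\qquad\theta Z_i+(Z_iy)Y.
\]
They span the tangent planes to the level sets of $\rho$. Where $y\neq0$ the second group suffices, and where $y=0$ the other two do, since $\theta>0$ there. The third group annihilates $y$. Hence the left side of \eqref{key} equals $-\theta\lambda^{-1}Y+2y^2\sum_i(Z_iy)Z_i$, and \eqref{key} holds with
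\[
N:=\nabla\rho+Cy\lambda^{-1}Y+2y\sum_i(Z_iy)Z_i.
\]
Finally, multiply all these fields by a cutoff $\chi$ supported in the collar and equal to $1$ near $\partial\Omega$, and add the fields $(1-\chi)e_i$ to the list of the $X_k$.\qed

Define the scalar operator
\[
Lh:=\sum_k\dv\big((X_kh)X_k\big)+\dv\big(\rho(Nh)N\big).
\]
It is symmetric on $C^\infty(\Ob)$, without any boundary condition, and
\begin{equation}\label{L}
L=\sum_kX_k^2+\rho N^2+N+\cD^1.
\end{equation}
In the collar coordinates given by the flow of $N$ we have $L=\sum X_k^2+\frac14\Delta_\zeta+\cD^1$, which is elliptic on $M$. Away from $\partial\Omega$, $L$ becomes elliptic on $M$ when we add the square of the generator of the rotations. By a partition of unity, $L$ is therefore the restriction to invariant functions of an elliptic operator on $M$. In particular \eqref{moser} applies to its powers, and
\begin{equation}\label{elliptic}
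\|h\|_{2j}\lesssim\|L^jh\|_0+\|h\|_0.
\end{equation}
The operator $L$ does not preserve $\cV$. The next result corrects this.

\begin{proposition}\label{commutant}
There is an operator $\cL=L-N+Q$ on vector fields, with $Q\in\cD^1$, such that:\\
$(1)$ $\cL\cV\subset\cV$;\\
$(2)$ $\partial_b\cL=(L+\cD^1)\partial_b+\cD^2$ and $\nabla\cL=(L+\cD^1)\nabla+\cD^2$.
\end{proposition}
\pf (1) Recall that
\begin{equation}\label{lie}
\curl(\xi\times X)=X\xi-\xi\cdot\nabla X+(\dv X)\xi-(\dv\xi)X.
\end{equation}
For $\xi\in\cV$ put $\xi^\sharp:=\rho N\xi-(N\rho)\xi=\rho^2N(\xi/\rho)$ and
\[
\cL\xi:=\sum_k\curl\big(\curl(\xi\times X_k)\times X_k\big)+\curl(\xi^\sharp\times N).
\]
This field is divergence free. It vanishes on $\partial\Omega$ because the $X_k$ are tangential and $\xi^\sharp$ vanishes to second order. So $\cL\xi\in\cV$.

By \eqref{lie}, the first sum equals $(\sum X_k^2+\cD^1)\xi$. Next, $\xi^\sharp=\cD^1\xi$ and $N\xi^\sharp=\rho N^2\xi-(N^2\rho)\xi$. Since $\dv\xi=0$, we also have
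\[
\dv\xi^\sharp=\big((\partial_i\rho)N-(N\rho)\partial_i\big)\xi^i+\rho(\partial_iN^l)\partial_l\xi^i-\xi\cdot\nabla(N\rho),
\]
and all fields acting on $\xi$ here are tangential. Hence $\cL=\sum X_k^2+\rho N^2+\cD^1$ on $\cV$. By \eqref{L} this has the form $L-N+Q$, and we use this formula to define $\cL$ on all vector fields.

(2) We have $\partial_b\cL-(L+Q)\partial_b=[\partial_b,L]-\partial_bN+[\partial_b,Q]$. The last term has order one. With $X\odot X':=\frac12(X\otimes X'+X'\otimes X)$, the principal coefficient of the other two is
\[
c=2\sum_k[b,X_k]\odot X_k+y\,N\odot N+2\rho\,[b,N]\odot N-b\odot N.
\]
Near $\partial\Omega$ we have $[b,X_k]\rho=-X_ky$. So, by \eqref{key},
\[
c\nabla\rho=-\sum_k(X_ky)X_k+yN-\tfrac12(b+yN)=0\quad\text{on }\partial\Omega.
\]
This is the first identity. Now replace $b$ by $e_i$ and $y$ by $\partial_i\rho$ in the formula for $c$. We get $\nabla\rho\cdot c\nabla\rho=\partial_i\rho-\partial_i\rho=0$ on $\partial\Omega$. Thus the coefficient of $\partial_z^2$ vanishes at $z=0$, and $[\partial_i,L]-\partial_iN$ belongs to $\cD^1\nabla$. This gives the second identity.\qed

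\begin{lemma}\label{powers}
Let $m=2j\geq2$ and let $\partial$ denote either $\partial_b$ or $\nabla$. Then:\\
$(1)$ $\partial\cL^j=(L^j+\cD^{m-1})\partial+\cD^m$;\\
$(2)$ $\cL^j-L^j$ and $(\cL^\dagger)^j-L^j$ belong to $\cD^{m-2}\nabla+\cD^{m-1}$;\\
$(3)$ there are $R_\partial\in L^j+\cD^{m-1}$ and $S_\partial\in\cD^m$ such that
\[
(v,\partial\cL^j\varphi)=(R_\partial v,\partial\varphi)+(S_\partial v,\varphi)
\]
for all smooth $v$ and all $\varphi\in\cV$.
\end{lemma}
\pf Write $\partial\cL=L'\partial+P$ with $L'\in L+\cD^1$ and $P\in\cD^2$. Then
\[
\partial\cL^j=(L')^j\partial+\sum_{i<j}(L')^iP\cL^{j-1-i},
\]
which proves (1). We may integrate $L'$ by parts with no boundary condition. The operators $P$ and $\cL$ act here on elements of $\cV$, so \eqref{parts} applies to them. This proves (3).

For (2), expand $(L\mp N+\cD^1)^j$. A product with a factor in $\cD^1$ lies in $\cD^{m-1}$. Any other product, except $L^j$, contains a factor $N\in\cD^0\nabla$. Every second order operator lies in $\cD^2\nabla+\cD^0$, so that $\nabla\cD^2\subset\cD^2\nabla+\cD^0$. We can therefore move this $\nabla$ to the right.\qed

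The errors in part (2) contain a full gradient, which costs two derivatives in general. On $\cV$ it costs only $3/2$, once the derivative along the field is controlled. Put $\|\xi\|_{k,b}:=\|\xi\|_k+\|\partial_b\xi\|_k$.

\begin{lemma}\label{gain}
For all even $m\geq2$ and all $\xi\in\cV$ we have
\[
\|\nabla\xi\|_{m-2}^2\lesssim\|\xi\|_{m-1,b}\,\|\xi\|_{m,b}.
\]
\end{lemma}
\pf Let $m=2$. On $\partial\Omega$ we have $b\cdot n=-y$ and, since $\xi$ vanishes there, $y^2|\nabla\xi|^2=|\partial_b\xi|^2$. Integrating $\partial_b(y|\nabla\xi|^2)$ gives
\[
-\int_\Omega(\partial_by)|\nabla\xi|^2=2(y\nabla\xi,\partial_b\nabla\xi)+\int_{\partial\Omega}|\partial_b\xi|^2.
\]
The fields $y\partial_i-(\partial_i\rho)b$ and $\rho\partial_i$ are tangential, so $\|y\nabla\xi\|_0+\|\rho\nabla\xi\|_0\lesssim\|\xi\|_{1,b}$. Lemma \ref{spaces} gives $\|\partial_b\nabla\xi\|_0+\|\partial_b\xi\|_{H^1(\Omega)}\lesssim\|\xi\|_{2,b}$. By the trace inequality
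\begin{equation}\label{trace}
\|h\|_{L^2(\partial\Omega)}^2\lesssim\|h\|_{L^2(\Omega)}\|h\|_{H^1(\Omega)},
\end{equation}
the right side of the identity is bounded by a multiple of $\|\xi\|_{1,b}\|\xi\|_{2,b}$. By \eqref{convex}, $-\partial_by+C(y^2+\rho^2)$ is positive on $\Ob$ for large $C$. The case $m=2$ follows.

For $m=2j\geq4$ let $\psi:=\cL^{j-1}\xi\in\cV$. By \eqref{elliptic} and Lemma \ref{powers} (1),
\[
\|\nabla\xi\|_{m-2}\lesssim\|\nabla\psi\|_0+\|\xi\|_{m-1},\qquad\|\psi\|_{k,b}\lesssim\|\xi\|_{k+m-2,b}.
\]
Now apply the case $m=2$ to $\psi$.\qed

\noindent\textbf{Remark} Let $b^\nu$ be a smooth family of divergence free fields, with $b^0$ convex at the wall. For small $\nu$, the same constant, collar, and cutoff work in Lemma \ref{fields}. The operators above then depend smoothly on $\nu$, and all the estimates are uniform. The norms themselves do not depend on $b$.

\section{The linearized equation}

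Fix $T>0$. A function is called {\bfi flat\/} if it vanishes to infinite order at $t=0$. Let $\cX$ be the space of smooth flat functions, scalar or vector valued, on $[0,T]\times\Ob$. In order to profit from the half derivative gained in Lemma \ref{gain}, we give $\partial_t$ the weight $1/8$:
\begin{align*}
\tn{h}_k&:=\|h\|_{L^2(0,T;H^k(M))}+\|h\|_{H^{8k}(0,T;L^2(M))},\\
[h]_k&:=\sup_t\Big(|h|_k+\sum_{l\leq8k}|\partial_t^lh|_0\Big).
\end{align*}
For $h\in\cX$ let $\widetilde h$ be its extension by zero to $t<0$ and by the operator of \cite{Seeley1964}, with compact support, to $t>T$. This extension acts only on the variable $t$. Let $\Delta_M$ be the Laplacian of an invariant metric and $\Lambda:=(1-\Delta_M)^{1/2}+\partial_t^8$. Then $\tn{h}_k$ is equivalent to $\|\Lambda^k\widetilde h\|_{L^2(\mathbb{R}\times M)}$, and we use the latter expression to define $\tn{h}_s$ for nonintegral $s$. The spectral theorem and the Sobolev inequality give
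\begin{equation}\label{interp}
\begin{gathered}
\|\partial_t^lh\|_{L^2H^k}\lesssim\tn{h}_{k+l/8},\qquad\tn{h}_k\lesssim[h]_k\lesssim\tn{h}_{k+4},\\
\tn{h}_s\leq\delta\tn{h}_m+C_\delta\tn{h}_0\qquad(0\leq s<m,\ \delta>0).
\end{gathered}
\end{equation}

Let $0\leq\nu\leq1$ and let $b$ be convex at the wall. For a time dependent field $\xi$ write
\[
U=U[\xi]:=(\xi,\xi_t,\partial_b\xi,\sqrt\nu\,\nabla\xi),\qquad W:=\sqrt\nu\,\nabla\xi_t.
\]
Note that $W$ is a component of $\partial_tU$. We study operators of the form
\begin{equation}\label{P}
\cP\xi:=G\xi_{tt}-\partial_b(G\partial_b\xi)-\nu\dv(\mathbb{G}\nabla\xi_t+\mathbb{H}\nabla\xi)-A_0U-A_1W,
\end{equation}
whose matrix coefficients are smooth on $[0,T]\times\Ob$, with $G$ symmetric. Let $K_m$ be one plus the sum of the norms $[\,\cdot\,]_m$ of the coefficients and of their first derivatives in $(t,x)$. We assume that, for some constant $K$,
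\begin{equation}\label{hyp}
K_4\leq K,\qquad G\geq K^{-1},\qquad\mathbb{G}\geq K^{-1},
\end{equation}
the last two as quadratic forms on vectors and on matrices respectively. The implicit constants below depend on $m,K,T,\Omega,b$, but not on $\nu$ or $K_m$. Put
\[
a(\psi,\varphi):=(G\psi_{tt},\varphi)+(G\partial_b\psi,\partial_b\varphi)+\nu(\mathbb{G}\nabla\psi_t,\nabla\varphi).
\]

\begin{lemma}[Energy inequality]\label{energy}
Let $\psi\in\cX$ take values in $\cV$, and set $E(t):=\|U[\psi]\|_0$ and $D(t):=\sqrt\nu\,\|\nabla\psi_t\|_0$. Suppose that
\begin{equation}\label{weakpsi}
a(\psi,\varphi)=(r_0,\varphi)+(r_1,\partial_b\varphi)+\sqrt\nu\,(r_2,\nabla\varphi)
\end{equation}
holds for $\varphi=\psi_t$, that $r_1(0)=0$, and that for some function $g(t)\geq0$
\begin{equation}\label{rbounds}
\|r_0\|_0\lesssim E+D+g,\qquad\|\partial_tr_1\|_0+\|r_2\|_0\lesssim E+g.
\end{equation}
Then $\sup_tE^2+\int_0^TD^2\lesssim\int_0^Tg^2$.
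\end{lemma}
\pf Integrate \eqref{weakpsi} over $[0,t]$, and integrate the term containing $r_1$ by parts in time. The time derivative of $(\psi,\psi)+\nu(\nabla\psi,\nabla\psi)$ is $O(E^2+ED)$. Hence
\[
E(t)^2+\int_0^tD^2\lesssim\|r_1(t)\|_0E(t)+\int_0^t(E+g)(E+D).
\]
Since $\|r_1(t)\|_0^2\leq T\int_0^t\|\partial_tr_1\|_0^2$, the inequalities of Young and Gronwall finish the proof.\qed

\begin{lemma}\label{apriori}
Let $\xi,\pi,h\in\cX$ satisfy $\xi(t)\in\cV$ and $\cP\xi+\nabla\pi=h$. Then, for all even $m\geq4$,
\begin{equation}\label{tame}
\tn{U}_m\lesssim\tn{h}_m+K_m\tn{h}_4.
\end{equation}
\end{lemma}
\pf With $h_1:=h+A_0U+A_1W$ the equation reads
\begin{equation}\label{weak}
a(\xi,\varphi)=(h_1,\varphi)-\nu(\mathbb{H}\nabla\xi,\nabla\varphi),\qquad\varphi\in\cV.
\end{equation}

\textit{Step 1: time derivatives.} For $l\geq0$, the field $\psi=\partial_t^l\xi$ satisfies \eqref{weakpsi} with
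\begin{gather*}
r_0=\partial_t^lh_1-[\partial_t^l,G]\xi_{tt},\qquad r_1=-[\partial_t^l,G]\partial_b\xi,\\
r_2=-[\partial_t^l,\mathbb{G}]W-\partial_t^l(\sqrt\nu\,\mathbb{H}\nabla\xi).
\end{gather*}
Let $k_i$ be the norm of the coefficients in $C^i([0,T],C^0(\Ob))$. By the Leibniz rule, \eqref{rbounds} holds with
\[
g=\|\partial_t^lh\|_0+\sum_{i=1}^lk_{i+1}\|\partial_t^{l-i}U\|_0.
\]
For $l=0$, Lemma \ref{energy} gives
\begin{equation}\label{zero}
\tn{U}_0\lesssim\tn{h}_0.
\end{equation}
For $l\geq1$, interpolation bounds the $L^2(0,T)$ norm of the sum by a multiple of $k_2\|U\|_{H^{l-1}L^2}+k_{l+1}\|U\|_{L^2L^2}$. Taking $l=8m$ we get
\begin{equation}\label{time}
\|U\|_{H^{8m}L^2}\lesssim\tn{h}_m+\tn{U}_{m-1/8}+K_m\tn{U}_0.
\end{equation}

\textit{Step 2: space derivatives.} Let $m=2j$ and $\psi=\cL^j\xi$. This time take
\[
g:=\|h\|_m+\sum_{l=0}^2\Big(\|\partial_t^lU\|_{m-1}+\|\nabla\partial_t^l\xi\|_{m-2}+K_m\|\partial_t^lU\|_2\Big).
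\]
By \eqref{elliptic} and Lemma \ref{powers} (2) we have $\|\xi\|_m+\|\xi_t\|_m\lesssim E+g$. Combining this with \eqref{elliptic} and Lemma \ref{powers} (1), we obtain
\begin{equation}\label{control}
\|U\|_m\lesssim E+g,\qquad\|W\|_m\lesssim E+D+g.
\end{equation}
Since $\cL$ preserves $\cV$, we may replace $\varphi$ by $\cL^j\varphi$ in \eqref{weak}. By \eqref{parts} and Lemma \ref{powers} (3), $\psi$ satisfies \eqref{weakpsi} for all $\varphi\in\cV$, with
\begin{align*}
r_0&=\big\{G\psi_{tt}-(\cL^\dagger)^j(G\xi_{tt})\big\}+(\cL^\dagger)^jh_1\\
&\qquad-S_{\partial_b}(G\partial_b\xi)-\sqrt\nu\,S_\nabla(\mathbb{G}W+\sqrt\nu\,\mathbb{H}\nabla\xi),\\
r_1&=\big\{G\partial_b\psi-R_{\partial_b}(G\partial_b\xi)\big\},\\
r_2&=\big\{\sqrt\nu\,\mathbb{G}\nabla\psi_t-R_\nabla(\mathbb{G}W)\big\}-R_\nabla(\sqrt\nu\,\mathbb{H}\nabla\xi).
\end{align*}
The operators outside the braces belong to $\cD^m$. By \eqref{moser} and \eqref{control}, these terms contribute $O(E+D+g)$ to $\|r_0\|_0$ and $O(E+g)$ to $\|r_2\|_0$.

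The first brace equals
\[
G(\cL^j-L^j)\xi_{tt}-[L^j,G]\xi_{tt}-\big((\cL^\dagger)^j-L^j\big)(G\xi_{tt}).
\]
By Lemma \ref{powers} (2) and \eqref{moser}, its norm is at most a multiple of $\|\nabla\xi_{tt}\|_{m-2}+\|\xi_{tt}\|_{m-1}+K_m\|\xi_{tt}\|_2$, hence of $g$. By Lemma \ref{powers} (1),
\[
r_1=-[L^j,G]\partial_b\xi+G\,\cD^{m-1}\partial_b\xi+\cD^{m-1}(G\partial_b\xi)+G\,\cD^m\xi,
\]
where the operators denoted by $\cD^k$ do not depend on $t$. So $\|\partial_tr_1\|_0\lesssim\|\xi\|_m+\|\xi_t\|_m+g\lesssim E+g$. The same decomposition bounds the last brace by a multiple of $\|W\|_{m-1}+K_m\|W\|_0+\|\xi_t\|_m\lesssim E+g$. Thus \eqref{rbounds} holds. Lemma \ref{energy} and \eqref{control} give
\begin{equation}\label{space}
\|U\|_{L^2H^m}\lesssim\|g\|_{L^2(0,T)}.
\end{equation}

\textit{Step 3: absorption.} For each frequency $\tau$, the real and imaginary parts of the Fourier transform in time of $\widetilde\xi$ belong to $\cV$. Apply Lemma \ref{gain} to them, multiply by $\tau^{2l}$, and integrate. For $l\leq2$, the Cauchy--Schwarz inequality yields
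\[
\|\nabla\partial_t^l\xi\|_{L^2H^{m-2}}^2\lesssim\|\partial_t^{2l}\widetilde U\|_{L^2H^{m-1}}\|\widetilde U\|_{L^2H^m}\lesssim\tn{U}_{m-1/2}\tn{U}_m.
\]
Adding \eqref{time} and \eqref{space} and using \eqref{interp}, we find
\[
\tn{U}_m\lesssim\tn{h}_m+\tn{U}_{m-1/8}+\tn{U}_{m-1/2}^{1/2}\tn{U}_m^{1/2}+K_m\tn{U}_3.
\]
By \eqref{interp} again, $\tn{U}_m\lesssim\tn{h}_m+K_m\tn{U}_3$. For $m=4$ we have $K_4\leq K$, so a further interpolation and \eqref{zero} give $\tn{U}_4\lesssim\tn{h}_4$. Inserting this in the estimate for general $m$ proves \eqref{tame}.\qed

\begin{theorem}\label{linear}
Assume \eqref{hyp}. For each $\nu\in[0,1]$ and $h\in\cX$ there is a unique pair $\xi,\pi\in\cX$ with $\xi(t)\in\cV$, $\int_\Omega\pi=0$, and $\cP\xi+\nabla\pi=h$. It satisfies \eqref{tame}.
\end{theorem}
\pf Only existence remains to be shown. In this proof $H^k$ denotes the usual space $H^k(\Omega)$. Let $V$ be the closure of $\cV$ in $H^1$.

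Suppose first that $\nu>0$. Solve \eqref{weak} with zero initial data in an increasing sequence of finite dimensional subspaces of $\cV$ whose union is dense in $V$. These solutions are flat, and Step 1 above applies to them. By induction on $l$, all their time derivatives are bounded in $L^2(0,T;V)$. In the limit we get a flat solution $\xi\in C^\infty([0,T],V)$ of \eqref{weak}.

Let $\mathcal{S}(t)$ be the solution operator of the Stokes problem for $-\nu\dv(\mathbb{G}(t)\nabla\,\cdot\,)$ in $V$. Since $\mathbb{G}$ is smooth and positive definite, $\mathcal{S}(t)$ is bounded from $H^{k-1}$ to $H^{k+1}\cap V$ for all $k\geq0$ (\cite{AgDoNi1964}, \cite{GiMo1982}). It therefore depends smoothly on $t$. The field $v=\xi_t$ satisfies
\[
v(t)=\mathcal{S}(t)\big(h-Gv_t+Q_1v\big)+\mathcal{S}(t)\,Q_2\int_0^tv(t')\,dt',
\]
where $Q_i$ is a differential operator in $x$ of order $i$ with smooth coefficients. If $v\in C^\infty([0,T],H^k)$ for some $k\geq1$, the first term belongs to $C^\infty([0,T],H^{k+1})$. With this term regarded as given, we have a Volterra equation, uniquely solvable both in $H^{k+1}\cap V$ and in $V$. So $v\in C^\infty([0,T],H^{k+1})$, and by induction $\xi\in\cX$.

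For $\nu=0$ we let $\nu\to0$ in the solutions just found. By Lemma \ref{apriori}, a subsequence converges in $C^\infty$ to a solution of \eqref{weak}. In both cases $h-\cP\xi$ is smooth, flat, and orthogonal to $\cV$. Hence it is the gradient of a unique $\pi\in\cX$ of mean zero.\qed

\section{The vanishing viscosity limit}

We recall what is needed from \cite{Hamilton1982}. A continuous map $\Phi$ between graded Fr\'echet spaces is {\bfi tame\/} if locally $\|\Phi(v)\|_k\leq C_k(1+\|v\|_{k+r})$ for a fixed $r$ and all large $k$. It is smooth tame if it is smooth and all its derivatives are tame. A space is tame if it is a direct summand, by tame linear maps, of the space of exponentially decreasing sequences in a Banach space.

The Nash--Moser theorem (Theorems II.3.1.1 and III.1.1.1 there) says the following. Let $\Phi$ be a smooth tame map from an open subset of a tame space to a tame space. Suppose that $D\Phi(v)$ is bijective for every $v$ and that $(v,h)\mapsto D\Phi(v)^{-1}h$ is continuous and tame. Then $\Phi$ is locally invertible, with smooth inverse.

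We grade $\cX$ by the norms $\tn{\cdot}_k$. Let $\cX_D$ be the subspace of vector fields vanishing on $\partial\Omega$, and $\cX_0$ the subspace of functions of mean zero at each time.

\begin{lemma}\label{tamespaces}
The spaces $\cX,\cX_D,\cX_0$ are tame. Smooth nonlinear differential operators in $(t,x)$ which map open subsets of these spaces to $\cX$, and which may depend smoothly on a parameter, are smooth tame.
\end{lemma}
\pf Let $\mathcal{H}$ be the space of invariant functions on $\mathbb{R}\times M$ lying in the domain of every power of $\Lambda$. The spectral projections of $\Lambda$ on the intervals $[e^i,e^{i+1})$ show that $\mathcal{H}$ is tame. The map $h\mapsto\widetilde h$ from $\cX$ to $\mathcal{H}$ is tame. It has a tame left inverse: subtract from an element of $\mathcal{H}$ the Seeley extension of its restriction to $t\leq0$, and restrict to $[0,T]$. So $\cX$ is tame. Subtracting the mean is a tame projection onto $\cX_0$. In the notation of Lemma \ref{spaces}, subtracting $\chi(z)h(\sigma,0)=\chi(z)(h-zI\partial_zh)$ is a tame projection onto $\cX_D$.

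The operators $\partial_t$ and $\partial_i$ are tame by Lemma \ref{spaces} and \eqref{interp}. Products and compositions with smooth functions are tame for the norms $[\,\cdot\,]_k$, by the usual $C^k$ estimates applied separately on $M$ and on $[0,T]$. The two gradings are tamely equivalent by \eqref{interp}.\qed

Let $(b^\nu,f^\nu)$ be a smooth family, with $\dv b^\nu=0$ and $b^0$ convex at the wall. An {\bfi approximate solution\/} is a family $(\bar u^\nu,\bar p^\nu)$, smooth on $[0,\nu_1]\times[0,T]\times\Ob$, with $\bar u^\nu(t)\in\cV$, which satisfies the first equation in \eqref{mhd} up to a flat error when $B$ is defined by Lemma \ref{material}. Let $\bar\eta^\nu$ be the flow of $\bar u^\nu$ and $\bar q^\nu:=\bar p^\nu\circ\bar\eta^\nu$. Near the origin of $\cX_D\times\cX_0\times\mathbb{R}$ define
\[
\Phi(w,q,\varepsilon):=\big(F^T\cA(\eta)+\nabla(\bar q^\nu+q),\ J-1,\ \varepsilon\big),\qquad\nu=\varepsilon^2,\quad\eta=\bar\eta^\nu+w,
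\]
where $\cA$ is formed with $\nu,b^\nu,f^\nu$. For small $w$, each $\eta(t)$ is $C^1$ close to a diffeomorphism and fixes $\partial\Omega$, so it is a diffeomorphism of $\Ob$. In particular $J-1$ has mean zero. By Lemma \ref{material}, $\Phi$ takes values in $\cX\times\cX_0\times\mathbb{R}$.

\begin{proposition}\label{inverse}
The map $\Phi$ is a diffeomorphism from a neighborhood of $0$ onto a neighborhood of $\Phi(0)$.
\end{proposition}
\pf By Lemma \ref{tamespaces}, $\Phi$ is smooth tame. We compute its derivative in $(w,q)$ at an arbitrary point near $0$. Write the variation of $\eta$ as $\delta\eta=J^{-1}F\xi$ with $\xi\in\cX_D$. The Piola identity gives
\[
\delta J=\dv(JF^{-1}\delta\eta)=\dv\xi.
\]
Since $(D\delta\eta)^T\cA=\nabla(\delta\eta\cdot\cA)-(D\cA)^T\delta\eta$, the variation of the first component is
\begin{multline*}
F^T\Big(\delta\eta_{tt}-\partial_b^2\delta\eta-\nu\partial_i\big(\gamma^{ij}\partial_j\delta\eta_t+\delta\gamma^{ij}\partial_j\eta_t\big)-Df(t,\eta)\delta\eta\Big)\\
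-(D\cA)^T\delta\eta+\nabla\pi,
\end{multline*}
where $\pi:=\delta q+\delta\eta\cdot\cA$. Here $\delta\gamma^{ij}$ is linear in $(\xi,\nabla\xi)$. By the Leibniz rule this expression is $\cP\xi+\nabla\pi$, with $\cP$ of the form \eqref{P} and
\[
G=J^{-1}F^TF,\qquad(\mathbb{G}\nabla\xi)_i=\gamma^{ij}G\,\partial_j\xi.
\]
All coefficients are smooth functions of $t,x,\sqrt\nu$ and of the derivatives of $\eta$ of order at most four. So \eqref{hyp} holds uniformly near $0$, and $K_m\lesssim1+\tn{w}_{m+r}$ for a fixed $r$.

Consider the equation $D\Phi\,(\delta\eta,\delta q,\delta\varepsilon)=(h,h',\varepsilon')$. It gives $\delta\varepsilon=\varepsilon'$. Moving $\varepsilon'\partial_\varepsilon\Phi$ to the right side, we are reduced to $\varepsilon'=0$, that is, to
\[
\cP\xi+\nabla\pi=h,\qquad\dv\xi=h'.
\]
Write $\xi=\mathcal{B}h'+\xi'$. Theorem \ref{linear}, with right side $h-\cP\mathcal{B}h'$, determines $\xi'$ and $\nabla\pi$, and hence $\delta\eta\in\cX_D$ and $\delta q\in\cX_0$. So $D\Phi$ is bijective. Its inverse satisfies tame estimates by \eqref{tame}, by parts (3) and (4) of Lemma \ref{spaces}, and by the remark at the end of Section \ref{operator}. Continuity follows from these estimates and the identity
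\[
D\Phi(v)^{-1}-D\Phi(v')^{-1}=D\Phi(v)^{-1}\big(D\Phi(v')-D\Phi(v)\big)D\Phi(v')^{-1}.
\]
The Nash--Moser theorem now applies.\qed

\begin{theorem}[The ideal flow]\label{ideal}
Let $b$ be convex at the wall and let the smooth data $(u_0,b,f)$ be compatible for $\nu=0$. Then, for some $T>0$, problem \eqref{mhd} with $\nu=0$ has a unique solution $(u,B)\in C^\infty([0,T]\times\Ob)$.
\end{theorem}
\pf Borel's lemma in the Fr\'echet space $\cV\times C^\infty(\Ob)$ gives a smooth curve $(\bar u,\bar p)$ on $[0,1]$ with derivatives $(u_j,p_j)$ at $t=0$. The associated magnetic field has derivatives $B_j$ there. Hence the constant family $(\bar u,\bar p)$ is an approximate solution for $b^\nu=b$ and $f^\nu=f-\nu\Delta\bar u$. We have $\Phi(0)=(h,0,0)$ with $h$ flat.

Let $\chi$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Since $h$ is flat, $\chi(t/\delta)h\to h$ in $\cX$ as $\delta\to0$. By Proposition \ref{inverse}, for small $\delta$ there is a solution of $\Phi(w,q,0)=(\chi(t/\delta)h,0,0)$. Then $J=1$, so $u:=\eta_t\circ\eta^{-1}$ takes values in $\cV$. Since $w$ is flat, $\eta(0)$ is the identity and $u(0)=u_0$. By Lemma \ref{material} we have a solution on $[0,\delta]$. It is unique by Lemma \ref{unique}.\qed

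\begin{theorem}[Absence of a boundary layer]\label{limit}
Let $(u_0^\nu,b^\nu,f^\nu)$ be a compatible family, with $b^0$ convex at the wall. Let $[0,T]$ be any interval on which the ideal solution $(u,B)$ with data $(u_0^0,b^0,f^0)$ is smooth. Then there is $\nu_0>0$ such that:\\
$(1)$ for $0\leq\nu\leq\nu_0$, problem \eqref{mhd} has a unique smooth solution $(u^\nu,B^\nu)$ on $[0,T]\times\Ob$;\\
$(2)$ the map $(\nu,t,x)\mapsto(u^\nu,B^\nu)(t,x)$ is $C^\infty$ on $[0,\nu_0]\times[0,T]\times\Ob$.\\
In particular \eqref{expansion} holds, and $(u^\nu,B^\nu)-(u,B)=O(\nu)$ in every $C^r$ norm.
\end{theorem}
\pf The coefficients $(u_j^\nu,p_j^\nu)$ are smooth in $\nu$. Borel's lemma gives a smooth family $(\hat u^\nu,\hat p^\nu)$ having these time derivatives at $t=0$, with $\hat u^\nu(t)\in\cV$. Normalize the ideal pressure $p$ to have mean zero. Then $(u-\hat u^0,p-\hat p^0)$ is flat, so that
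\[
\bar u^\nu:=u+\hat u^\nu-\hat u^0,\qquad\bar p^\nu:=p+\hat p^\nu-\hat p^0
\]
is an approximate solution on $[0,T]$. It is exact for $\nu=0$, that is, $\Phi(0)=0$.

By Proposition \ref{inverse}, $\varepsilon\mapsto\Phi^{-1}(0,0,\varepsilon)$ is a smooth curve defined near $\varepsilon=0$. As in the preceding proof, it gives solutions of \eqref{mhd} with $\nu=\varepsilon^2$ on all of $[0,T]$, and these are smooth in $(\varepsilon,t,x)$. By Lemma \ref{unique} they are even in $\varepsilon$. A smooth even function of $\varepsilon$ is a smooth function of $\varepsilon^2$, also in the presence of parameters (\cite{Whitney1943}). This proves (2), and \eqref{expansion} is Taylor's formula.\qed

The compatibility conditions depend on $\nu$. We now show that requiring a compatible family places no restriction on the ideal flow.

\begin{theorem}[Every ideal flow is a limit]\label{every}
Let $(u,B)$ be a smooth solution of \eqref{mhd} with $\nu=0$ on $[0,T]$, with force $f$ and with $b$ convex at the wall. Then for small $\nu\geq0$ there are solutions $(u^\nu,B^\nu)$ of the viscous equations on $[0,T]$, with the same force $f$, which are smooth in $(\nu,t,x)$ and reduce to $(u,B)$ at $\nu=0$.
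\end{theorem}
\pf The ideal equations are invariant under the substitution $(u,B,p,f)(t)\mapsto(-u,B,p,f)(-t)$. So Theorem \ref{ideal} also gives a solution on an interval $[-\delta,0]$. It has the same Taylor series at $t=0$ as $(u,B)$, which therefore extends smoothly to $[-\delta,T]$. By Lemma \ref{material}, $B(-\delta)$ is convex at the wall.

Let $\chi(t)$ be smooth, equal to $1$ near $t=-\delta$ and to $0$ for $t\geq0$. Near $t=-\delta$, the pair $(u,B)$ solves the viscous equations with force $f^\nu:=f-\nu\chi\Delta u$. Hence $(u(-\delta),B(-\delta),f^\nu)$ is a compatible family at time $-\delta$. Apply Theorem \ref{limit} on $[-\delta,T]$ and restrict to $[0,T]$, where $f^\nu=f$.\qed

\section{The case of positive resistivity}

We now add $-\kappa\curl\curl B$ to the right side of the induction equation. At a perfectly conducting no-slip wall, $n\times\curl B=0$ and $B\cdot n$ keeps its initial value. The field is no longer transported, so the material representation is lost. However, Theorem \ref{ideal} provides an ideal flow which vanishes on the wall, and such a flow is an admissible test function for the viscous equations.

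By a {\bfi Leray--Hopf solution\/} we mean a pair $(u',B')$ of divergence free fields in $L^2(0,T;H^1(\Omega))$, weakly continuous in $L^2(\Omega)$, with the following properties. On $\partial\Omega$ we have $u'=0$ and $B'\cdot n=b\cdot n$. The momentum equation holds when tested against smooth curves in $\cV$. For every smooth field $\psi$,
\[
(B',\psi)\big|_0^t=\int_0^t(B',\psi_t)+(u'\times B'-\kappa\curl B',\curl\psi).
\]
Finally, with $\|\cdot\|$ the norm of $L^2(\Omega)$,
\[
\tfrac12\big(\|u'\|^2+\|B'\|^2\big)\big|_0^t+\int_0^t\nu\|\nabla u'\|^2+\kappa\|\curl B'\|^2\leq\int_0^t(f,u').
\]
Such solutions are given by the Galerkin construction of \cite{SeTe1983}, after one subtracts from $B'$ the time independent harmonic gradient with normal component $b\cdot n$.

\begin{theorem}\label{resistive}
Let $(u,B)$ be the solution given by Theorem \ref{ideal}, and let $[0,T]$ be any interval on which it is smooth. There is a constant $C$ such that, for all $\nu,\kappa\in(0,1]$ and every Leray--Hopf solution $(u',B')$ with force $f$,
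\[
\sup_{0\leq t\leq T}\big(\|u'-u\|+\|B'-B\|\big)\leq C\big(\|u'(0)-u_0\|+\|B'(0)-b\|+\nu+\kappa^{3/4}\big).
\]
\end{theorem}
\pf Let $w=u'-u$ and $\beta=B'-B$. Test the equations for $(u',B')$ with $(u,B)$, which is allowed since $u(t)\in\cV$. Combining the result with the ideal equations and the energy inequality gives
\[
\tfrac12\big(\|w\|^2+\|\beta\|^2\big)\big|_0^t+\int_0^t\nu(\nabla u',\nabla w)+\kappa(\curl B',\curl\beta)\leq\int_0^t\mathcal{Q}(w,\beta),
\]
with $\mathcal{Q}$ as in \eqref{Q}. The term $\int_\Omega B'\cdot\nabla(w\cdot\beta)$ again vanishes, since $B'\in L^6$ and $w\cdot\beta\in W_0^{1,3/2}$ for almost every $t$. We have $|\mathcal{Q}|\lesssim\|w\|^2+\|\beta\|^2$ and
\[
\nu(\nabla u',\nabla w)=\nu\|\nabla w\|^2-\nu(\Delta u,w)\geq-\|w\|^2-C\nu^2.
\]
Since $\beta$ is divergence free and tangential, $\|\beta\|_{H^1(\Omega)}\lesssim\|\beta\|+\|\curl\beta\|$. An integration by parts, \eqref{trace}, and Young's inequality give
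\begin{align*}
\kappa|(\curl B,\curl\beta)|&\leq C\kappa\big(\|\beta\|+\|\beta\|^{1/2}\|\curl\beta\|^{1/2}\big)\\
&\leq\kappa\|\curl\beta\|^2+\|\beta\|^2+C\kappa^{3/2}.
\end{align*}
Hence $\kappa(\curl B',\curl\beta)\geq-\|\beta\|^2-C\kappa^{3/2}$, and Gronwall's inequality gives the result.\qed

\end{document}
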